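\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\TT{\mathbb T}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cE{\mathcal E}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\Mb{\overline{M}}
\def\fM{\mathfrak M}
\def\fN{\mathfrak N}
\def\fF{\mathfrak F}
\def\fB{\mathfrak B}
\def\fY{\mathfrak Y}
\def\be{\mathbf e}
\def\vir{\mathrm{vir}}
\def\ch{\operatorname{ch}}
\def\td{\operatorname{td}}
\def\ev{\operatorname{ev}}

\title[Quantum K-theory and Gopakumar--Vafa invariants]
{Quantum K-invariants and \\ Gopakumar--Vafa invariants in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a Calabi--Yau threefold every K-theoretic Gromov--Witten
invariant of non-zero degree, in any genus and with any descendant or
permutation-equivariant insertions, is a linear combination of
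Gopakumar--Vafa invariants with universal integer coefficients. For the
invariants without insertions the transformation is invertible over the
integers. This proves the equivalence of the two theories conjectured by
Chou and Lee, who established it in genus $0$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a Calabi--Yau threefold. The moduli stack $\Mb_g(X,\beta)$ of
connected genus-$g$ stable maps of class $\beta\neq 0$ has virtual
dimension zero. The degree $N_{g,\beta}$ of its virtual fundamental class
is the Gromov--Witten invariant, and is a rational number. There are two
ways to obtain integers from it. The first one is arithmetical: the
{\em Gopakumar--Vafa invariants} $n_{h,\gamma}$ \cite{GV} are defined by
\begin{equation}\label{GV}
\sum_{g,\,\beta\neq0}N_{g,\beta}\,u^{2g-2}Q^{\beta}
=\sum_{h,\,\gamma\neq0}n_{h,\gamma}\sum_{k\geq1}\frac1k
\Big(2\sin\frac{ku}{2}\Big)^{2h-2}Q^{k\gamma},
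\end{equation}
and their integrality is a theorem of Ionel and Parker \cite{IP}. The
second one is sheaf-theoretic: the {\em quantum K-invariants}
\cite{GiW,Lee}
\[ K_{g,\beta}:=\chi\big(\Mb_g(X,\beta);\cO^{\vir}\big) \]
are integers by definition.

In genus $0$ the relation between the two is understood. Jockers--Mayr
\cite{JM} and Garoufalidis--Scheidegger \cite{GS} predicted a linear
formula for the K-theoretic J-function in terms of the numbers
$n_{0,\gamma}$. Chou and Lee \cite{CL1,CL2} proved it using the genus-$0$
Riemann--Roch theorem of Givental and Tonita \cite{GT}. They conjectured
\cite{CL} that in all genera the two sets of invariants are related by an
integral linear transformation.

In higher genus, Givental \cite{Gi} expressed quantum K-invariants of any
target through cohomological ones, as a sum over graphs whose vertices
carry twisted invariants of the orbifolds $X\times B\ZZ_M$. On its face
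this expression is non-linear in the Gromov--Witten invariants, and its
coefficients are not integers.

In this paper we prove the conjecture. By a {\em Calabi--Yau threefold} we
mean a smooth quasi-projective complex threefold $X$ such that $K_X$ has
degree $0$ on every complete curve, and all $\Mb_g(X,\beta)$ with
$\beta\neq0$ are proper. Curve classes are taken modulo numerical
equivalence. We allow {\em tautological insertions} $V$, built from the
universal curve and from vector bundles $E=(E_1,\dots,E_s)$ on $X$. They
are defined in Section 1, and include descendants, permutations of marked
points, Hodge bundles and level structures. We write
$\langle V;E\rangle_{g,\beta}$ for the resulting invariants, and put
\[ \be(\gamma):=\big(c_1(E_1)\cdot\gamma,\dots,c_1(E_s)\cdot\gamma\big)
\in\ZZ^s. \]

\medskip

{\tt Main Theorem.} {\em
{\rm (a)} There are integers $c(g;h,d)$ and $c'(g;h,d)$, with
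$c(g;g,1)=c'(g;g,1)=1$, such that for every Calabi--Yau threefold, every
$g\geq0$ and every $\beta\neq0$,
\begin{align*}
K_{g,\beta}&=\sum_{d|\beta}\sum_{h=0}^{g}c(g;h,d)\,n_{h,\beta/d},\\
n_{g,\beta}&=\sum_{d|\beta}\sum_{h=0}^{g}c'(g;h,d)\,K_{h,\beta/d}.
\end{align*}

{\rm (b)} For every tautological insertion $V$ of genus $g$ there are
integers $c_V(h,d,\be)$, where $0\leq h\leq g$, $d\geq1$, $\be\in\ZZ^s$,
such that for all $X$, $E$ and $\beta\neq0$,}
\begin{equation}\label{main}
\langle V;E\rangle_{g,\beta}
=\sum_{d|\beta}\sum_{h=0}^{g}c_V\big(h,d,\be(\beta/d)\big)\,n_{h,\beta/d}.
\end{equation}

\medskip

Sections 1 and 2 contain the definitions and Kawasaki's formula, which
turns a quantum K-invariant into an integral over stable maps with a
symmetry. In Section 3 we state three propositions and derive the theorem
from them. They are proved in Sections 4--6. A few comments on the theorem
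come first.

1. Dividing a symmetric stable map by its symmetry, we obtain a point of
another moduli stack of virtual dimension zero. Kawasaki's integral thus
becomes a weighted count of such points. The weight of a point makes sense
for any nodal curve with a collection of vector bundles, with no reference
to $X$, and it does not change when the curve is smoothed. This gives
linearity and universality. Integrality of the coefficients is then read
off from one toric threefold.

2. Part (a) expresses $n_{g,\beta}$ as an integer combination of Euler
characteristics. In particular it gives an algebraic proof of the
integrality of Gopakumar--Vafa invariants, which does not use \cite{IP}.
It does use the toric case \cite{Pe,Ko}.

3. The principle that curve counts on threefolds are universal, and can be
tested on local models, is central to \cite{IP} and to Pardon's work
\cite{Pa}. There it comes from transversality for generic almost complex
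or complex structures. Here we never perturb $X$.

4. We do not obtain a closed formula for the coefficients. They are given
by the integrals \eqref{a} together with \eqref{c}, and can also be found
from examples. For instance, for lines in the resolved conifold one has
$n_0=1$, $n_1=0$, and $\Mb_1(X,\beta)=\Mb_{1,1}\times\PP^1$, with
$\cO^{\vir}=(1-\lambda\boxtimes\cO(1))^2$, where $\lambda$ is the Hodge
line bundle. Since $\chi(\Mb_{1,1};\lambda^k)=1,0,0$ for $k=0,1,2$, we get
$c(1;0,1)=1$. So $K_{1,\beta}=n_{1,\beta}+n_{0,\beta}$ for every primitive
class on every Calabi--Yau threefold.

\section{Invariants and insertions}

Let $\fM_{g,(n)}$ be the stack of connected nodal projective curves $C$ of
arithmetic genus $g$, with an {\em unordered} set $P$ of $n$ distinct
smooth points. For $n=0$ we write $\fM_g$. These are smooth Artin stacks.
Fix positive integers $r_1,\dots,r_s$.

A {\em tautological insertion} of genus $g$ is a perfect complex $V$ on
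the stack of tuples $(C,P;\cE_1,\dots,\cE_s)$, where
$(C,P)\in\fM_{g,(n)}$ and $\cE_i$ is a vector bundle of rank $r_i$ on $C$.

Let $\cM=[\Mb_{g,n}(X,\beta)/S_n]$ be the stack of stable maps
$f:(C,P)\to X$ of class $\beta$. Given vector bundles $E_i$ of ranks $r_i$
on $X$, we pull $V$ back to $\cM$ by putting $\cE_i=f^*E_i$, and define
\[ \langle V;E\rangle_{g,\beta}:=\chi(\cM;\cO^{\vir}\otimes V)\in\ZZ. \]
Here $\cO^{\vir}$ is the virtual structure sheaf of \cite{Lee}.

For $n=s=0$ and $V=\cO$ this is $K_{g,\beta}$. Descendant invariants
\[ \chi\Big(\Mb_{g,n}(X,\beta);\cO^{\vir}\otimes
\bigotimes_i\ev_i^*E_i\otimes L_i^{k_i}\Big) \]
arise by pushing forward along the finite \'etale map which forgets the
order of the points. If some of the inputs coincide, a product of
symmetric groups acts on the sheaf cohomology. The multiplicities of its
irreducible representations arise in the same way, and the supertraces of
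permutations, used in \cite{Gi}, are integer combinations of these
multiplicities. One may further tensor with Schur functors of the Hodge
bundle, or with powers of $\det R\Gamma(C,\cE_i)$.

\section{Kawasaki's formula}

The inertia stack $I\cM$ parameterizes tuples $(C,P,f,\sigma)$, where
$\sigma$ is an automorphism of $(C,P)$ with $f\sigma=f$. A perfect complex
$W$ on which $\sigma$ acts splits into eigencomplexes $W_\zeta$, indexed
by roots of unity. Put
\[ \ch_\sigma W:=\sum_\zeta\zeta\,\ch W_\zeta,\qquad
\td_\sigma W:=\td(W_1)\prod_{\zeta\neq1}\td_\zeta(W_\zeta), \]
where $\td_\zeta$ is the invertible multiplicative class equal to
$(1-\zeta^{-1}e^{-x})^{-1}$ on a line bundle with first Chern class $x$.
All Chow groups have complex coefficients.

The virtual tangent complex of $\cM$ sits in the triangle
\begin{equation}\label{tri}
R\Gamma(C,f^*T_X)\longrightarrow\TT^{\vir}_{\cM}\longrightarrow
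\TT_{\fM_{g,(n)}},
\end{equation}
where we denote a complex by its fibre. The $\sigma$-invariant part of
$\TT^{\vir}_{\cM}$ defines a perfect obstruction theory on $I\cM$. The
virtual form \cite{To} of Kawasaki's theorem \cite{Ka} states that
\begin{equation}\label{KRR}
\chi(\cM;\cO^{\vir}\otimes V)
=\int_{[I\cM]^{\vir}}\ch_\sigma(V)\,\td_\sigma(\TT^{\vir}_{\cM}).
\end{equation}
It requires an embedding of $\cM$ into a smooth proper Deligne--Mumford
stack with the resolution property. Such an embedding exists by \cite{Kr},
since $\cM$ is a quotient stack with projective coarse space.

We will also use virtual pull-backs \cite{Ma}. Let $q:\fN\to\fM$ be a
morphism of Deligne--Mumford type between smooth Artin stacks. Its
cotangent complex is perfect in degrees $[-1,0]$. Hence for every
Deligne--Mumford stack $B\to\fM$ there is an operation
$q^!:A_*(B)\to A_*(B\times_{\fM}\fN)$. It commutes with proper
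push-forwards, Gysin maps and Chern classes. Suppose that $B$ and
$B\times_{\fM}\fN$ have perfect obstruction theories which form a
compatible triple with the cotangent complex of $q$. Then $q^!$ takes one
virtual class to the other \cite[Section 4]{Ma}.

\section{Statement of the steps}

Call a morphism $\kappa:\widehat C\to\Sigma$ of families of connected
nodal curves a {\em contraction} if
$R\kappa_*\cO_{\widehat C}=\cO_\Sigma$. On a geometric fibre this means
that $\kappa$ collapses some trees of rational curves, each attached to
the rest of $\widehat C$ at one or two points. The stabilization of a
non-constant map to $X$ is a contraction, and it commutes with base change
\cite{BM}.

Fix $g$ and $n$. Let $\fN_h$ be the stack of tuples
$(\Sigma;C,P,\phi,\sigma)$, where

(i) $\Sigma\in\fM_h$, $(C,P)\in\fM_{g,(n)}$, and $\phi:(C,P)\to\Sigma$ is
a stable map;

(ii) $\sigma$ is an automorphism of $(C,P)$ with $\phi\sigma=\phi$;

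(iii) the induced morphism $C/\sigma\to\Sigma$ is a contraction.

\noindent
Stability forces $\sigma$ to have finite, locally constant order. In
characteristic $0$ the quotient $C/\sigma$ is again a family of nodal
curves, and its formation commutes with base change. Condition (iii) reads
\begin{equation}\label{inv}
(R\phi_*\cO_C)^\sigma=\cO_\Sigma .
\end{equation}
In particular $H^1(\cO_\Sigma)=H^1(\cO_C)^\sigma$, so $\fN_h$ is empty for
$h>g$. Let $\fN_h^m\subset\fN_h$ be the open and closed substack where
$\sigma^m=1$, and let $q:\fN_h\to\fM_h$ remember $\Sigma$. Note that $X$
plays no role in these definitions.

\medskip

{\tt Proposition 1.} {\em The stack $\fN_h^m$ is smooth, and
$q:\fN_h^m\to\fM_h$ is proper and of Deligne--Mumford type. The stack
$I\cM$ is the open and closed substack of
\[ \bigsqcup_{h\leq g,\ \gamma\neq0}\Mb_h(X,\gamma)\times_{\fM_h}\fN_h \]
on which the composite $C\to\Sigma\to X$ has class $\beta$. Its virtual
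class is the restriction of $\sum q^![\Mb_h(X,\gamma)]^{\vir}$.}

\medskip

{\tt Proposition 2.} {\em There are complex numbers $a_V(h,d,\be)$,
independent of $X$ and $E$, such that
\[ \langle V;E\rangle_{g,\beta}
=\sum_{d|\beta}\sum_{h=0}^g a_V\big(h,d,\be(\beta/d)\big)\,N_{h,\beta/d}.\]
For $n=s=0$ and $V=\cO$, the coefficient of $N_{g,\beta}$ is $1$.}

\medskip

{\tt Proposition 3.} {\em There is a Calabi--Yau threefold $Y$, all of
whose Gopakumar--Vafa invariants are integers, and a divisor $D$ on $Y$,
with the following property. For every $h\geq0$ there are classes
$\gamma_1,\gamma_2$ such that $D\cdot\gamma_j=1$, $n_{h',\gamma_j}=0$ for
$h'>h$, and}
\[ |n_{h,\gamma_1}|=3h+5,\qquad |n_{h,\gamma_2}|=3h+4. \]

\medskip

Let us derive the Main Theorem. Expanding \eqref{GV}, we find
\[ N_{g,\beta}=\sum_{k|\beta}\sum_{h\leq g}b(g;h,k)\,n_{h,\beta/k}, \]
with universal rational $b(g;h,k)$ and $b(g;g,1)=1$. So Proposition 2
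gives \eqref{main} with the complex coefficients
\begin{equation}\label{c}
c_V(h,d,\be):=\sum_{d'k=d}\ \sum_{h'=h}^{g}a_V(h',d',k\be)\,b(h';h,k).
\end{equation}

We prove that they are integers by induction on $d$, and for fixed $d$ by
induction on $h$, for all $\be$ at once. Given $(h,d,\be)$, take
$Y,D,\gamma_j$ from Proposition 3, and put
\[ E_i=\cO_Y^{\oplus(r_i-1)}\oplus\cO_Y(e_iD),\qquad\beta=d\gamma_j. \]
Since $D\cdot\gamma_j=1$, the class $\gamma_j$ is primitive and
$\be(\gamma_j)=\be$. Formula \eqref{main} becomes
\[ \langle V;E\rangle_{g,d\gamma_j}=\sum_{k|d}\sum_{h'=0}^g
c_V\Big(h',k,\frac dk\,\be\Big)\,n_{h',(d/k)\gamma_j}. \]
The left side is an integer. So are the terms with $k<d$, and the terms
with $k=d$, $h'<h$, by induction. The terms with $k=d$, $h'>h$ vanish.
Hence $c_V(h,d,\be)\,n_{h,\gamma_j}\in\ZZ$ for $j=1,2$. As $3h+4$ and
$3h+5$ are coprime, $c_V(h,d,\be)\in\ZZ$.

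This proves (b) and the first formula of (a). For the second, consider the
lower triangular integer matrices $C_d=(c(g;h,d))_{g,h\geq0}$. The matrix
$C_1$ has units on the diagonal, so its inverse is integral. The recursion
\[ C'_1=C_1^{-1},\qquad
C'_d=-\sum_{k|d,\ k<d}C'_k\,C_{d/k}\,C_1^{-1}\quad(d>1) \]
defines lower triangular integer matrices $C'_d=(c'(g;h,d))$, which invert
the transformation.

\section{Quotient curves}

Here we prove Proposition 1. Describing $I\cM$ through the quotients
$C/\sigma$ goes back to \cite{GT,Gi}. Comparing virtual classes over
stacks of nodal curves is a technique of \cite{Be,Co}.

\medskip

{\em Properness.} Consider the tuples which satisfy (i), (ii) and
$\sigma^m=1$, and for which $\phi$ has degree at most $m$ over each
component of $\Sigma$. The last condition follows from (iii). Locally on
$\fM_h$ the universal curve is projective, and these tuples lie in the
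relative inertia stack of a stack of stable maps of bounded degree to its
fibres. That inertia stack is proper and of Deligne--Mumford type over the
base. So it suffices to show that (iii) is an open and closed condition on
it.

Write $\kappa:\widehat C=C/\sigma\to\Sigma$. The cone of
$\cO_\Sigma\to R\kappa_*\cO_{\widehat C}$ commutes with base change, and
its support is proper over the base. So (iii) is open.

For closedness, take a family over a discrete valuation ring whose generic
fibre is a contraction. By specialization of cycles, the special fibre
$\kappa_0$ has degree one over each component of $\Sigma_0$. Hence
$\cO_\Sigma\to\kappa_*\cO_{\widehat C}$ is an isomorphism outside finitely
many points of $\Sigma_0$. The sheaf $\kappa_*\cO_{\widehat C}$ is flat
over the ring, and $\cO_\Sigma$ has depth $2$ at these points. So the map
is an isomorphism everywhere, and $\kappa$ has connected fibres. A nodal
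curve is seminormal, which gives
$\kappa_{0*}\cO_{\widehat C_0}=\cO_{\Sigma_0}$. Finally,
$\widehat C_0$ and $\Sigma_0$ have the same arithmetic genus, so
$R^1\kappa_{0*}\cO_{\widehat C_0}=0$.

\medskip

{\em Smoothness.} Let $\fF^m$ be the stack of triples $(C,P,\sigma)$ with
$\sigma^m=1$. Taking invariants of a finite group is exact. So $\fF^m$ is
smooth, and its tangent complex is the invariant part of
$\TT_{\fM_{g,(n)}}$. We claim that the forgetful map $\fN_h^m\to\fF^m$ is
\'etale, that is, a contraction deforms uniquely together with its source.

Let $\kappa:\widehat C\to\Sigma$ be a contraction over an Artinian ring,
and let $\widehat C'$ be a flat lift of $\widehat C$ over a small
extension. Since $R\kappa_*\cO_{\widehat C}=\cO_\Sigma$, the sheaf
$\kappa_*\cO_{\widehat C'}$ on the topological space of $\Sigma$ defines a
flat lift $\Sigma'$, with a contraction $\widehat C'\to\Sigma'$. If
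$\widehat C'\to\Sigma''$ is any other lift of $\kappa$, then
$\cO_{\Sigma''}\to\kappa_*\cO_{\widehat C'}$ is a map between flat lifts
of $\cO_\Sigma$, and so is an isomorphism. Stability depends only on the
closed fibre. This proves the claim.

\medskip

{\em The fibre product.} Let $(C,P,f,\sigma)$ be a family in $I\cM$. The
map $f$ descends to $C/\sigma$. Stabilizing, we factor it as
\[ C\stackrel{\phi}{\longrightarrow}\Sigma
\stackrel{\bar f}{\longrightarrow}X, \]
where $\bar f$ is an unpointed stable map and $C/\sigma\to\Sigma$ is a
contraction. A component collapsed by $\phi$ is collapsed by $f$, so
$\phi$ is stable. We obtain a family in the fibre product.

Conversely, let $\bar f$ be stable and
$(\Sigma;C,P,\phi,\sigma)\in\fN_h$. We check on geometric fibres that
$f=\bar f\phi$ is stable. Let $A$ be the normalization of a component of
$C$ collapsed by $f$. If $\phi$ collapses it, there is nothing to prove.
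Otherwise $A$ covers the normalization $Z$ of a component of $\Sigma$
collapsed by $\bar f$. Every point of $A$ over a node of $\Sigma$ comes
from a node of $C$. Let $\nu$ denote the number of points coming from
nodes. Hurwitz' formula gives
\[ 2g(A)-2+\nu(A)\geq\deg(A/Z)\,\big(2g(Z)-2+\nu(Z)\big)>0, \]
as required.

Moreover, $\Sigma$ is the stabilization of $C/\sigma\to X$. Indeed, the
stabilization maps to $\Sigma$ by a contraction. A contraction between
unpointed stable maps is an isomorphism, because a rational tree attached
at one or two points has an unstable component. So the two constructions
are mutually inverse. The class of $f$ is locally constant, so prescribing
it selects an open and closed substack.

\medskip

{\em Virtual classes.} By \eqref{tri}, the obstruction theory of $I\cM$
relative to $\fF^m$ is given by $R\Gamma(C,f^*T_X)^\sigma$. The same is
true relative to $\fN_h^m$, which is \'etale over $\fF^m$. The obstruction
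theory of $\Mb_h(X,\gamma)$ relative to $\fM_h$ is given by
$R\Gamma(\Sigma,\bar f^*T_X)$. Both are induced by the differentials of
the universal maps, and $f=\bar f\phi$. So pull-back by $\phi$ is a
morphism of obstruction theories
\[ R\Gamma(\Sigma,\bar f^*T_X)\longrightarrow R\Gamma(C,f^*T_X)^\sigma. \]
By \eqref{inv} and the projection formula it is an isomorphism. Therefore
the absolute obstruction theories of $I\cM$ and $\Mb_h(X,\gamma)$ form a
compatible triple with the cotangent complex of $q$, and $q^!$ relates the
virtual classes. Proposition 1 is proved.

\section{Conservation of number}

We turn to Proposition 2. First we define the coefficients.

Given a family in $\fN_h$ and vector bundles $\cT,\cE_1,\dots,\cE_s$ on
$\Sigma$, of ranks $3,r_1,\dots,r_s$, the automorphism $\sigma$ acts on
$(C,P;\phi^*\cE_1,\dots,\phi^*\cE_s)$, and hence on $V$. So the base of
the family carries the class
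\[ \alpha:=\ch_\sigma(V)\ \td_\sigma\big(\TT_{\fM_{g,(n)}}\big)\
\td_\sigma\big(R\Gamma(C,\phi^*\cT)\big). \]
It is compatible with base change. For $\cT=\bar f^*T_X$ and
$\cE_i=\bar f^*E_i$ it is the integrand of \eqref{KRR}.

For each $h$ fix, once and for all, a smooth curve $\Sigma_h$ of genus $h$
and a point $p$ on it. Let $Z_{h,d}$ be the part of the fibre of $q$ over
$\Sigma_h$ where $\phi$ has degree $d$. It is open and closed in the
inertia stack of $[\Mb_{g,n}(\Sigma_h,d)/S_n]$, so it is proper. It
carries the cycle $[Z_{h,d}]^{\vir}$, the restriction of
$q^![\operatorname{Spec}\CC]$. Take $\cT=\cO^{\oplus3}$ and
$\cE_i=\cO^{\oplus(r_i-1)}\oplus\cO(e_ip)$, and define
\begin{equation}\label{a}
a_V(h,d,\be):=\int_{[Z_{h,d}]^{\vir}}\alpha .
\end{equation}

\medskip

Now fix $X,E,\beta$. Choose $m$ such that $\sigma^m=1$ on $I\cM$ and on
all $Z_{h,d}$ with $h\leq g$, $d|\beta$. Choose line bundles
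$H_1,\dots,H_\rho$ on $X$ whose degrees distinguish curve classes. By
Proposition 1, the integral \eqref{KRR} is a finite sum of contributions
of pairs $(h,\gamma)$. We compute the contribution of an arbitrary pair.

Let $\fB$ be the stack of tuples
\[ (\Sigma;\ \cT,\ \cE_1,\dots,\cE_s,\ \cL_1,\dots,\cL_\rho), \]
where $\Sigma\in\fM_h$, and $\cT,\cE_i,\cL_j$ are vector bundles on
$\Sigma$ of ranks $3,r_i,1$ and total degrees
$0,\ c_1(E_i)\cdot\gamma,\ H_j\cdot\gamma$. Since
$c_1(T_X)\cdot\gamma=0$, pulling back $T_X,E_i,H_j$ defines a morphism
$\Mb_h(X,\gamma)\to\fB$.

{\em The stack $\fB$ is smooth and connected.} Indeed, deformations of a
vector bundle along a deformation of a curve are unobstructed, so
$\fB\to\fM_h$ is smooth. Therefore the tuples with smooth $\Sigma$ are
dense in $\fB$. They form a connected stack, because the stack of smooth
genus-$h$ curves is connected, and so is the stack of bundles of given
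rank and degree on a smooth curve.

Let $\fY\subset\fB\times_{\fM_h}\fN_h^m$ be the open and closed substack
where $\deg\phi^*\cL_j=H_j\cdot\beta$ for all $j$. By Proposition 1 it is
proper over $\fB$, and its pull-back to $\Mb_h(X,\gamma)$ is the part of
$I\cM$ we are considering. For a point $b:\operatorname{Spec}\CC\to\fB$
put
\[ \Phi(b):=\int_{\fY_b}\alpha\cap q^![\operatorname{Spec}\CC]. \]

{\em The function $\Phi$ is constant.} Let $B\to\fB$ be a smooth morphism
from a connected affine scheme over which $\Sigma$ is projective. Let
$\pi:\fY_B\to B$ be the projection, and write
\[ \pi_*\big(\alpha\cap q^![B]\big)
=\Phi_B\cdot[B]+(\text{cycles of smaller dimension}). \]
Since $B$ is smooth, each closed point $b\in B$ is regularly embedded. Its
Gysin map commutes with $\pi_*$, with $\alpha$ and with $q^!$, and kills
the cycles of smaller dimension. So $\Phi(b)=\Phi_B$. Such charts cover
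the connected stack $\fB$, and the claim follows.

The class $[\Mb_h(X,\gamma)]^{\vir}$ has dimension zero. It can be written
as a finite sum $\sum w_i\,(b_i)_*[\operatorname{Spec}\CC]$, with
$w_i\in\QQ$ and $\sum w_i=N_{h,\gamma}$. As $q^!$ commutes with proper
push-forwards, the contribution of $(h,\gamma)$ to \eqref{KRR} equals
\[ \sum_iw_i\,\Phi(b_i)=\Phi\cdot N_{h,\gamma}. \]

It remains to evaluate $\Phi$ at a convenient point of $\fB$, which need
not come from a map to $X$. Take $\Sigma=\Sigma_h$, with $\cT$ and $\cE_i$
as in \eqref{a} for $\be=\be(\gamma)$, and with any $\cL_j$ of the
prescribed degrees. Since $\Sigma_h$ is irreducible, $\phi$ has a single
degree $d\geq1$, and $\deg\phi^*\cL_j=d\,(H_j\cdot\gamma)$. So the fibre
of $\fY$ is empty unless $\beta=d\gamma$ for some $d$, and in that case it
is $Z_{h,d}$. Thus
\[ \Phi=\begin{cases}
a_V\big(h,d,\be(\gamma)\big)&\text{if }\beta=d\gamma,\\
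0&\text{if $\beta$ is not a positive multiple of $\gamma$.}
\end{cases} \]
Summing over $(h,\gamma)$ gives the formula of Proposition 2.

Finally, let $n=s=0$ and $V=\cO$. An unpointed genus-$g$ stable map of
degree $1$ to $\Sigma_g$ is an isomorphism, and has $\sigma=1$. Near it
$q$ coincides with the \'etale map $\fN_g^1\to\fF^1=\fM_g$. So $Z_{g,1}$
is a reduced point with its fundamental class, and $\alpha=1$ on it. The
coefficient of $N_{g,\beta}$ is therefore $1$, and Proposition 2 is
proved.

\section{Test classes}

Let $S$ be the blow-up of $\PP^1\times\PP^1$ at the points $(0,0)$ and
$(\infty,\infty)$. It is a toric del Pezzo surface. Denote by $A,B$ the
classes of the two rulings, by $F_1,F_2$ the exceptional curves, and by
$K$ the canonical class. Let $Y$ be the total space of $K$. Every
non-constant stable map to $Y$ factors through the zero section. So $Y$ is
a Calabi--Yau threefold in our sense, and its curve classes are those of
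$S$. We use two known results about toric Calabi--Yau threefolds.

\medskip

(A) The numbers $n_{h,\gamma}$ are integers, and for fixed $\gamma$ they
vanish for large $h$ \cite{Ko}; see also \cite{Pe}. These papers start
from the topological vertex formula, which holds by \cite{MNOP,MOOP}.

\medskip

(B) Let
\[ \mathcal Z=\sum_W(-1)^{\dim T_W}\,y^{\chi(\cO_W)}Q^{[W]}
=\sum_\beta\mathcal Z_\beta(y)\,Q^\beta \]
be the Donaldson--Thomas series. The sum is over the torus-invariant
subschemes $W\subset Y$ with proper support of dimension at most one, and
$T_W$ is the tangent space to the Hilbert scheme (see \cite{BF} for the
sign). Then the coefficients of $\mathcal Z/\mathcal Z_0$ are Laurent
expansions of rational functions of $y$, and
$\log(\mathcal Z/\mathcal Z_0)$ equals the left side of \eqref{GV} under
the substitution $y=-e^{iu}$ \cite{MNOP,MOOP}.

\medskip

The next lemma is the top-genus case of a formula of Katz, Klemm and Vafa
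\cite{KKV}. We include a proof.

\medskip

{\tt Lemma.} {\em Let $\gamma$ be a primitive nef class on $S$ with
$\gamma^2>0$. Put $h=1+\gamma\cdot(\gamma+K)/2$ and
$r=\gamma\cdot(\gamma-K)/2$. Then $n_{h',\gamma}=0$ for $h'>h$, and
$n_{h,\gamma}=(-1)^r(r+1)$.}

\medskip

{\tt Proof.} Since $\gamma$ is primitive, (A) and (B) show that the
coefficient of $Q^\gamma$ in $\log(\mathcal Z/\mathcal Z_0)$ is the finite
sum
\[ \sum_{h'}n_{h',\gamma}\,y^{1-h'}(1+y)^{2h'-2}. \]
We must show that its lowest term is $(-1)^r(r+1)\,y^{1-h}$. We have
$\mathcal Z_0=1+O(y)$. So it is enough to examine collections of
one-dimensional invariant subschemes $W$ of total class $\gamma$, and to
find those with the least total $\chi(\cO_W)$.

An invariant $W$ is preserved by the scaling of the fibres of $Y\to S$. So
its structure sheaf pushes forward to
$\bigoplus_{i\geq0}\cO_{W_i}(-iK)$, for subschemes
$W_0\supset W_1\supset\cdots$ of $S$. Let $C_i$ be the divisorial part of
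$W_i$. As $-K$ is ample,
\[ \chi(\cO_W)\geq-\frac12\sum_iC_i\cdot(C_i+K). \]
List the non-zero divisors $C_i$ of all members of the collection as
$G_1,\dots,G_l$, so that $\sum G_a=\gamma$. The total Euler characteristic
is at least
\[ -\frac12\sum_aG_a\cdot(G_a+K)
=1-h+\frac12\sum_aG_a\cdot(\gamma-G_a). \]
A nef effective divisor of positive square is numerically connected, by
the Hodge index theorem. So $G_a\cdot(\gamma-G_a)>0$ whenever $l\geq2$.
Hence the total is at least $1-h$. Equality holds exactly when the
collection consists of a single $W$, and $W$ is a divisor $G\in|\gamma|$
on $S$.

By Kodaira vanishing, $\cO_S(\gamma)$ has no higher cohomology, and
$h^0(\cO_S(\gamma))=r+1$. So $|\gamma|$ contains exactly $r+1$ invariant
divisors. The normal bundle of $G$ in $Y$ is an extension of $K|_G$ by
$\cO_G(G)$. We have $H^0(K|_G)=0$, because $H^0(S,K)=0$ and
$H^1(S,K-G)=H^1(S,G)^*=0$. Therefore $\dim T_G=h^0(\cO_G(G))=r$, and each
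of these divisors contributes $(-1)^r$. \qed

\medskip

Given $h\geq0$, put
\[ \gamma_1=2A+(h+1)B-F_1,\qquad\gamma_2=\gamma_1-F_2. \]
The degrees of these classes on the six toric curves
\[ F_1,\quad F_2,\quad A-F_1,\quad A-F_2,\quad B-F_1,\quad B-F_2 \]
are $1,0,h,h+1,1,2$ and $1,1,h,h,1,1$ respectively. So both classes are
nef, and both have degree $1$ on the pull-back $D$ of $F_1$ to $Y$.
Furthermore,
\[ \gamma_1^2=4h+3,\quad -K\cdot\gamma_1=2h+5,\qquad
\gamma_2^2=4h+2,\quad -K\cdot\gamma_2=2h+4. \]
Both have arithmetic genus $h$, and the values of $r+1$ are $3h+5$ and
$3h+4$. Together with (A) and the Lemma, this gives Proposition 3, the
last step needed for the Main Theorem.

\end{document}
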